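\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\def\eps{\varepsilon}
\def\phi{\varphi}
\def\N{{\mathbb N}}
\def\Q{{\mathbb Q}}
\def\bA{{\mathbf A}}
\def\bB{{\mathbf B}}
\def\bJ{{\mathbf J}}
\def\bZ{{\mathbf Z}}
\def\cA{{\mathcal A}}
\def\cD{{\mathcal D}}
\def\cE{{\mathcal E}}
\def\cF{{\mathcal F}}
\def\cN{{\mathcal N}}
\def\cO{{\mathcal O}}
\def\cV{{\mathcal V}}
\def\id{\mathrm{id}}
\def\Int{\operatorname{int}}
\def\Sub{\operatorname{Sub}}

\begin{document}

\title[The classification of cores]{Cores of tent map inverse limits are exactly as hard to classify as countable graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Core Ingram Conjecture predicts that the slope of a tent map can be read off from the topology of the core of its inverse limit space. We determine the exact complexity of the underlying classification problem: homeomorphism of cores is Borel bireducible with isomorphism of countable graphs. In one direction we attach to every core a countable structure which is a complete topological invariant. In the other direction we encode every countable linear order in a core whose slope lies in any prescribed interval.
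\end{abstract}

\section{Introduction}\label{sec:intro}

Inverse limits have served as models of attractors since the work of Williams \cite{Wil}, and those of unimodal maps occur as attracting sets in the H\'enon family \cite{BaHo}. This gives their topological classification a dynamical meaning.

The basic examples come from the tent maps $T_s(x)=\min\{sx,s(1-x)\}$, with critical point $c=1/2$ and $c_i=T_s^i(c)$. We consider the non-renormalizable slopes $s\in(\sqrt2,2]$. For $s<2$, the space $\varprojlim([0,1],T_s)$ consists of a ray and the \emph{core}
$$X_s:=\varprojlim([c_2,c_1],T_s).$$
Barge, Bruin \& \v Stimac \cite{BBS} proved Ingram's conjecture that the full space determines $s$. Their proof uses the ray, which is not part of the attractor. The \emph{Core Ingram Conjecture} asserts that $X_s$ alone determines $s$.

This was confirmed for finite critical orbits by Kailhofer \cite{Kai} and \v Stimac \cite{Sti}, and for Fibonacci-like maps by Bruin \& \v Stimac \cite{BS}. After partial results of Good \& Raines \cite{GR}, it was proved for all non-recurrent critical points by Anu\v si\'c, Bruin \& \v Cin\v c \cite{ABC}, whose paper is our starting point.

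We treat all slopes at once, and ask how complicated a complete invariant of $X_s$ has to be. An equivalence relation $E$ is \emph{Borel reducible} to $F$ if there is a Borel map $\Phi$ with $xEy\iff\Phi(x)F\Phi(y)$. Two relations are \emph{bireducible} if each is reducible to the other, see \cite{Gao}.

\begin{theorem}\label{thm:main}
The relation ``$X_s$ is homeomorphic to $X_t$'' on $(\sqrt2,2]$ is Borel bireducible with isomorphism of countable graphs.
\end{theorem}

The two halves of this statement are a classification and a proof that it cannot be simplified.

\begin{theorem}\label{thm:upper}
There is a Borel assignment of a countable structure to every $s\in(\sqrt2,2]$ such that $X_s$ and $X_t$ are homeomorphic if and only if their structures are isomorphic.
\end{theorem}

\begin{theorem}\label{thm:lower}
For every open interval $P\subset(\sqrt2,2)$ there is a Borel map $L\mapsto s(L)\in P$, defined on the linear orders on $\N$, such that $X_{s(L)}$ and $X_{s(L')}$ are homeomorphic if and only if $L$ and $L'$ are isomorphic. For each $s(L)$ the critical point is recurrent and $\omega(c)$ is a Cantor set. The homeomorphism type of $X_{s(L)}$ does not depend on $P$.
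\end{theorem}

In particular the Core Ingram Conjecture fails in every interval of slopes, and non-recurrence in \cite{ABC} cannot be weakened to non-density of the critical orbit. Removing the ray turns the equality relation into the most complicated isomorphism relation of countable structures, which is also the complexity of homeomorphism of dendrites \cite{CDM}. On the other hand, cores are strictly easier to classify than arbitrary continua, whose homeomorphism relation is a universal orbit equivalence relation \cite{Zie,CG}.

The proof of Theorem~\ref{thm:upper} rests on a trichotomy. If the critical orbit is not dense, a countable family of transversals can be matched up under any homeomorphism. If it is dense but long branches are rare, the core carries a canonical countable lattice of closed sets. All remaining cores are homeomorphic to each other. For Theorem~\ref{thm:lower} we steer the critical orbit so that gaps between folding points occur in all possible ways, except that they cannot swallow the points of certain copies of a compact set $C$. The resulting core depends only on the order type of $C$, and it remembers the germs of $C$.

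Several ideas come from earlier work. Building prescribed compositions of folds near the critical point goes back to Barge, Brucks \& Diamond \cite{BBD}. Our homeomorphisms come from approximately commuting diagrams \cite{Mio}, constructed by a back-and-forth argument in the spirit of projective Fra\"iss\'e theory \cite{IS}. Straightening of transversals is familiar from flow equivalence \cite{PS}, and coding orders by finite blocks from \cite{FS}. Lemma~\ref{lem:lap} is a relative of \cite[Lemma 1]{ABC}.

Section~\ref{sec:pre} collects facts on compositions of folds, and Section~\ref{sec:upper} proves Theorem~\ref{thm:upper}. In Sections~\ref{sec:guarded} and~\ref{sec:constr} we define and construct the maps used for Theorem~\ref{thm:lower}. Section~\ref{sec:homeo} builds homeomorphisms between their cores, and Section~\ref{sec:class} completes the proofs.

\section{Preliminaries}\label{sec:pre}

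\subsection{Tent maps}
Intervals are compact and non-degenerate unless stated otherwise. We rescale $[c_2,c_1]$ to $I=[0,1]$, so that $T_s$ becomes $f_s(x)=\min\{sx+2-s,\ s(1-x)\}$.

More generally, let $\sqrt2<\lambda_0\le\lambda_1\le2$. A continuous map $f:I\to I$ is \emph{expanding unimodal} if it increases on $[0,c]$, decreases on $[c,1]$, satisfies $f(c)=1$ and $f(1)=0$, and its difference quotients on these two intervals have modulus in $[\lambda_0,\lambda_1]$. Under $f^2$ an interval grows by a factor at least $\lambda_0^2/2>1$, unless both it and its image contain $c$, in which case its second image is $I$. So $f$ is \emph{locally eventually onto}. By \cite{Par,MS}, $f$ is conjugate to $f_s$, where
\begin{equation}\label{eq:slope}
s=\lim_{n\to\infty}\operatorname{Var}(f^n)^{1/n}\in[\lambda_0,\lambda_1].
\end{equation}

Let $\beta:I\to[c,1]$ be the inverse of the decreasing branch, and let $p$ be its fixed point. A \emph{lap} of a map is a maximal interval of monotonicity. The \emph{critical orbit} $\{f^n(c):n\ge0\}$ contains $0$, $1$ and all turning values of all iterates of $f$.

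\subsection{Inverse limits}
Let $X=\varprojlim(I,f)$, with projections $\pi_n$ satisfying $f\pi_{n+1}=\pi_n$. Define embeddings $\iota_n:I\to X$ by $\pi_{n+j}\iota_n=\beta^j$ for $j\ge0$. Then $\iota_n=\iota_{n+1}\beta$, and the arcs $\iota_n(I)$ increase to a dense line.

Let $\Sub(X)$ be the space of subcontinua with the Hausdorff metric. Two subcontinua are close if their $\pi_n$-images are close enough for a large $n$. In particular $\iota_n(\pi_n(A))\to A$ for all $A\in\Sub(X)$.

A \emph{folding point} is a point with no neighbourhood homeomorphic to the product of a Cantor set and an open arc. We use Raines' theorem \cite[Theorem 2.2]{Rai}: \emph{$x\in X$ is a folding point if and only if $\pi_n(x)\in\omega(c)$ for all $n$.}

\begin{lemma}\label{lem:extreme}
If $x$ is an interior point of an arc $G\subset X$ and $\pi_n(x)$ is an endpoint of $\pi_n(G)$, then $\pi_n(x)$ lies on the critical orbit.
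\end{lemma}

\begin{proof}
The point $x$ divides $G$ into two arcs. If $\pi_m(x)$ is an endpoint of $\pi_m(G)$, their $\pi_m$-images are nested. This cannot happen for infinitely many $m$, since the arcs are not nested. So $\pi_m(x)\in\Int\pi_m(G)$ for some $m>n$, and $\pi_m(x)$ is a turning point of $f^{m-n}$.
\end{proof}

The next lemma is a form of Mioduszewski's theorem \cite{Mio}. Let $I_k$, $k\ge0$, be copies of $I$, with maps $u_k:I_{k+1}\to I_k$ and $v_k:I_{k+2}\to I_k$. Call $\eps_k>0$ \emph{small} if every composition of these maps starting at $I_k$, including the empty one, sends $\eps_k$-close points to $2^{-k}$-close points. This condition involves only $u_0,\dots,u_{k-1}$ and $v_0,\dots,v_{k-2}$.

\begin{lemma}\label{lem:diagram}
If $\|u_ku_{k+1}-v_k\|\le\eps_k$ with $\eps_k$ small for all $k\ge2$, then $\varprojlim(I_{2k},v_{2k})$ and $\varprojlim(I_{2k+1},v_{2k+1})$ are homeomorphic.
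\end{lemma}

\begin{proof}
Replacing $v_k$ by $u_ku_{k+1}$ in a composition changes it by at most $2^{-k}$. Hence the limits
$$y_j=\lim_k u_j\cdots u_{2k-1}(x_{2k}),\qquad x_{2j}=\lim_k v_{2j}\cdots v_{2k-2}(y_{2k})$$
are uniform. They define mutually inverse maps between the first space and $\varprojlim(I_k,u_k)$. The second space is treated in the same way.
\end{proof}

\subsection{Folding maps}
A \emph{fold} is a continuous map of an interval with exactly two laps, strictly monotone on each. A \emph{folding map} is a finite composition of folds and embeddings of intervals. Iterates of $f$ and restrictions of folding maps are folding maps. An interval $Y'$ is a \emph{lift} of $Y$ under $g$ if $g$ maps it homeomorphically onto $Y$.

\begin{lemma}\label{lem:lap}
If $g$ is a folding map on $J$, then $J$ contains a lift of $g(J)$. In particular, if $g(Y')=Y$ and $g(\Int Y')\subset\Int Y$, then $Y'$ is a lift of $Y$.
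\end{lemma}

\begin{proof}
The first statement is clear for a fold and is preserved under composition. For the second, apply it to $g|_{Y'}$.
\end{proof}

\begin{lemma}\label{lem:retract}
Let $u'\le u<v\le w$. Let $F$ be a folding map on $[u,w]$ for which $[u,v]$ is a lift of $F([u,w])$. Define $\rho$ as the identity on $[u',v]$ and as $(F|_{[u,v]})^{-1}F$ on $[v,w]$. Then $\rho$ is a folding map.
\end{lemma}

\begin{proof}
We claim that for any folding map $F$ on $[u,w]$ with $F(w)\in F([u,w))$ there are a turning point $t$ and a decreasing embedding $\mu:[t,w]\to[u,t]$ with $\mu(t)=t$ and $F\mu=F$. Write $F=F_1h$, where $h$ is a fold with turning point $t_0$. If $h([t_0,w])\subset h([u,t_0])$, take $t=t_0$. Otherwise $h([u,t_0])\subset h([t_0,w))$. Then the hypothesis holds for $F|_{[t_0,w]}$, which is a composition of fewer folds, and the claim follows by induction.

If $w>v$, the claim applies and gives $t\ge v$. Extend $\mu$ by the identity on $[u',t]$. This is a fold, and $\rho=\rho|_{[u',t]}\circ\mu$. Now use induction on the number of laps of $F$.
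\end{proof}

\subsection{Grids and detours}
\begin{definition}
A \emph{grid} on an interval $J$ consists of a compact nowhere dense set $\Sigma\subset\Int J$ with at least two points, the \emph{skeleton}, and finitely many components of $J\setminus\Sigma$, the \emph{holes}, which contain no endpoint of $J$. The other components are \emph{regions}, and the two outermost ones are \emph{end regions}. The \emph{mesh} is the largest length of a region. We write $x\sim y$ if $x=y$ or if $x$ and $y$ lie in the same region. Two maps into $J$ are \emph{equivalent}, $g\sim g'$, if $g(x)\sim g'(x)$ for all $x$.
\end{definition}

Let $\phi:I\to I$ be an embedding. Name the endpoints $b_0,b_1$ of $I$ so that $b_0,\phi(0),\phi(1),b_1$ occur in this order. The \emph{detour} of $\phi$ is a map $q:J\to I$ with five laps, whose end and turning values are
$$\phi(0),\ b_1,\ b_0,\ b_1,\ b_0,\ \phi(1).$$
Up to reparametrization $q$ is a restriction of $f_2^3$, so it is a folding map. There are increasing embeddings $\kappa_1,\kappa_2:I\to J$, onto an initial and a final interval of $J$, with $q\kappa_j=\phi$.

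The following lemma is the source of the homeomorphisms between cores of different slopes. It says that a folding map which contains a copy of $gq$ factors approximately through $g$.

\begin{lemma}\label{lem:reroute}
Fix a grid on $I$, with extreme skeleton points $e_0<e_1$. Let $g,F:I\to I$ be folding maps, let $\phi$ be an embedding with $g\phi\sim\id$, and let $q$ be its detour. Suppose that $F\psi\sim gq$ for an embedding $\psi:J\to I$. Then there are folding maps $r,\tau:I\to I$ such that $gr\sim F$ and:
\begin{enumerate}
\item $\tau$ is the identity off the end regions and maps each end region into itself;
\item $r=q\psi^{-1}$ on $\psi([\kappa_1(1),\kappa_2(0)])$;
\item $r=\phi\tau F$ off $\psi([\kappa_1(e_1),\kappa_2(e_0)])$;
\item every turning value of $r$ is a turning value of $q$ or of $\phi\tau F$.
\end{enumerate}
\end{lemma}

\begin{proof}
By symmetry we may assume that $\psi$ is increasing. The folding maps $F\psi\kappa_j$ are equivalent to the identity. By Lemma~\ref{lem:lap} there are $0<a<e_0$ and $e_1<b<1$, and intervals $\Lambda_j\subset\Int\psi\kappa_j(I)$, which $F$ maps increasingly onto $[a,b]$. Here $\psi\kappa_j([e_0,e_1])\subset\Int\Lambda_j$. Let $\tau$ be the identity on $[a,b]$, and let it fold $[0,a]$ into $[a,e_0)$ and $[b,1]$ into $(e_1,b]$.

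Let $Y$ be the convex hull of $\Lambda_1\cup\Lambda_2$. Apply Lemma~\ref{lem:retract} to $\tau F$ on the right of $\Lambda_2$, and then on the left of $\Lambda_1$. We get a folding map $\rho:I\to Y$ which is the identity on $Y$ and equals $(F|_{\Lambda_j})^{-1}\tau F$ beyond $\Lambda_j$. Choose an increasing embedding $\psi':Y\to J$ which equals $\kappa_jF$ on $\Lambda_j$ and equals $\psi^{-1}$ on the interval in (2). Put $r=q\psi'\rho$.

Then (2) holds, and $r=\phi\tau F$ on and beyond each $\Lambda_j$. On these sets $gr\sim F$. On each of the two remaining intervals $r$ is injective, and $F$ and $gr$ take values in the same end region. This proves the lemma.
\end{proof}

\section{A complete invariant}\label{sec:upper}

In this section $f=f_s$. A \emph{fine lattice} on $X$ is a countable family of closed sets which contains $\emptyset$, is closed under finite unions and intersections, and contains finite covers of $X$ of arbitrarily small mesh. Its maximal filters are exactly the families of all members containing a given point, and its members form a base for the closed sets. So, as in Wallman's theorem \cite{Wal}, \emph{continua with isomorphic fine lattices are homeomorphic}.

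Let $\Gamma$ be the closure of the critical orbit. Since $f$ is locally eventually onto, $\Gamma$ is nowhere dense or equal to $I$. A \emph{branch} is the image under $f^m$ of a lap of $f^m$, for some $m\ge1$. Let $\Theta_\delta\subset\Gamma$ be the closure of the set of endpoints of branches of length at least $\delta$. We say that $s$ is of
\begin{itemize}
\item \emph{type I} if $\Gamma$ is nowhere dense;
\item \emph{type II} if $\Gamma=I$ and every $\Theta_\delta$ is nowhere dense;
\item \emph{type III} if some $\Theta_\delta$ has interior points.
\end{itemize}
These are three Borel sets of slopes.

\subsection{Slopes of type I}
Call a subset of $X_s$ \emph{standard} if it equals $\pi_n^{-1}(Y)$, where $Y\subset I$ is closed and its boundary in $I$ is a finite subset of $\Q(s)\setminus\Gamma$. If $Y$ is finite we speak of a \emph{standard cut}. The standard sets form a fine lattice $\cN_s$.

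If $U\subset I\setminus\Gamma$ is an open interval, then $f^j$ maps each component of $f^{-j}(U)$ homeomorphically onto $U$. So $\pi_n^{-1}(U)$ is a product $T\times U$ with $T$ a Cantor set, which we call a \emph{box}.

Every non-folding point $x$ lies in a box. Indeed, $\pi_m(x)\notin\omega(c)$ for some $m$, and if $\pi_m(x)=f^j(c)$, then $\pi_{m+j+1}(x)\notin\Gamma$.

The boundary of a standard set is a standard cut, and so is every clopen subset of a standard cut. Conversely, \emph{a closed set whose boundary is a standard cut is standard}. To see this, note that it meets each open half of a box around the cut in a relatively clopen set. Hence it agrees with a standard set near every point, and compactness applies.

\begin{proposition}\label{prop:I}
If $s,t$ are of type I and $X_s$, $X_t$ are homeomorphic, then $\cN_s$ and $\cN_t$ are isomorphic.
\end{proposition}

\begin{proof}
Let $h:X_s\to X_t$ be a homeomorphism which maps the members of a finite set $\cF\subset\cN_s$ to standard sets, and let $A\in\cN_s$. We find a homeomorphism $h'$ which has the same effect on $\cF$ and maps $A$ to a standard set. A back-and-forth argument then gives an inclusion-preserving bijection from $\cN_s$ to $\cN_t$.

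Write $A$ and the members of $\cF$ as preimages under the same $\pi_n$. Then $\partial A$ is a finite union of fibres $\pi_n^{-1}(y)$. If such a fibre lies in the boundary of a member of $\cF$, its $h$-image is already a standard cut. Surround the other fibres by disjoint boxes $T\times U$ which miss the boundaries of the members of $\cF$.

Fix such a box, with central fibre $T\times\{y\}$, and let $\theta\in T$. The point $h(\theta,y)$ is not a folding point. So there are a clopen set $T_1\ni\theta$ and an interval $U_1\subset U$ around $y$ such that $h(T_1\times U_1)$ lies in a box $\pi_m^{-1}(U')$ of $X_t$. On each arc $h(\{\theta'\}\times U_1)$ with $\theta'\in T_1$ the map $\pi_m$ is injective. Choose $y'\in\Q(t)$ strictly between its values at the two ends of the arc for $\theta'=\theta$. After shrinking $T_1$, the same holds for all $\theta'\in T_1$. Then $\pi_m^{-1}(y')\cap h(T_1\times U_1)$ is the $h$-image of the graph of a continuous function $T_1\to\Int U_1$. It is clopen in $\pi_m^{-1}(y')$, and hence a standard cut.

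Partitioning $T$ into finitely many such sets, we get a continuous function $T\to U$ whose graph is mapped by $h$ to a standard cut. Let $\chi$ be a homeomorphism which is supported in the boxes, preserves each arc $\{\theta\}\times U$, and takes each central fibre to the corresponding graph. It preserves the members of $\cF$. For $h'=h\chi$, the boundary of $h'(A)$ is a standard cut.
\end{proof}

\subsection{Slopes of type II}
A non-degenerate $D\in\Sub(X)$ is a \emph{hook} if every neighbourhood of $D$ in $\Sub(X)$ contains four continua, three of which are pairwise disjoint and contained in the fourth. The set $\cD$ of hooks is a topological invariant. It is closed among the non-degenerate subcontinua, and hence locally compact.

\begin{lemma}\label{lem:hook}
For any slope, a non-degenerate $D\in\Sub(X)$ is a hook if and only if every $\pi_n(D)$ is a limit of branches.
\end{lemma}

\begin{proof}
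Let $A_1,A_2,A_3\subset A$ be as in the definition, and choose $m$ so that the intervals $\pi_{n+m}(A_i)$ are disjoint. The middle one contains a lift of its image under $f^m$. The lap of $f^m$ containing this lift cannot contain either of the other two intervals, because the images overlap. So it lies in $\pi_{n+m}(A)$, and its image is close to $\pi_n(D)$.

Conversely, let $[u,v]$ be a lap of $f^m$, mapped increasingly (say) onto $[a,b]$. Some $f^l$ has three disjoint lifts of $I$. Lifting $[u,v]$ into the middle one, we may assume that $f^m$ is onto on both sides of $[u,v]$. Let $v'>v$ be the first point with $f^m(v')=a$. Then $f^m\le b$ on $[v,v']$, since otherwise Lemma~\ref{lem:lap} would make $f^m$ monotone from $u$ to a point beyond $v$. Arguing likewise on the left, we get three consecutive intervals with image $[a,b]$. Shrink them slightly, and apply $\iota_{n+m}$ to them and to their convex hull.
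\end{proof}

\begin{lemma}\label{lem:manyhooks}
Let $s$ be of type II. For every $\eps>0$ there is $\delta>0$ such that, for all $k$, every $A\in\Sub(X)$ with $|\pi_k(A)|\ge\eps$ contains a hook $D$ with $|\pi_k(D)|\ge\delta$.
\end{lemma}

\begin{proof}
Using the shift we may take $k=0$. Choose $\delta$ so that every interval of length $\eps/3$ contains an interval of length $4\delta$ disjoint from $\Theta_{\eps/3}$. Let $U$ be such an interval in the middle third of $Y=\pi_0(A)$. For each $n$ let $Y_n\subset\pi_n(A)$ be a lift of $Y$ under $f^n$, and let $U_n\subset Y_n$ correspond to $U$.

Since $\Gamma=I$, some $f^m$ has a turning point $t$ whose value lies in $U_n$, over the middle half of $U$. Move away from $t$ until $f^m$ first reaches $\partial U_n$, and apply Lemma~\ref{lem:lap} to the interval traversed. This gives a branch $D_n$ with an endpoint $y_n\in U_n$ and with $|f^n(D_n\cap U_n)|\ge\delta$.

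If $D_n$ reached an endpoint of $Y_n$, then $f^n(y_n)\in U$ would be an endpoint of a branch of length at least $\eps/3$. So $D_n\subset Y_n$, and $f^j(D_n)$ is a branch for all $j\le n$. By Lemma~\ref{lem:hook}, any limit point of the arcs $\iota_n(D_n)$ is a hook as required.
\end{proof}

For $A_1,A_2\in\Sub(X)$ let $[A_1,A_2]$ be the smallest subcontinuum containing both. It is the limit of the arcs $\iota_m(Y_m)$, where $Y_m$ is the convex hull of $\pi_m(A_1\cup A_2)$. Let $\cE$ be the set of triples $(D_1,D_2,A)\in\cD\times\cD\times\Sub(X)$ which are limits of triples $(A_1,A_2,[A_1,A_2])$ of subcontinua. This is a locally compact space which depends only on the topology of $X$. For a compact open set $\cO\subset\cE$, let $E(\cO)$ be the union of the third coordinates of its elements.

\begin{proposition}\label{prop:II}
If $s$ is of type II, then $\cD$ and $\cE$ are totally disconnected, and the sets $E(\cO)$ generate a fine lattice $\cN_s$. Every homeomorphism between cores of type II induces an isomorphism of these lattices.
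\end{proposition}

\begin{proof}
The set $\Theta=\bigcup_{\delta>0}\Theta_\delta$ is meagre, so it contains no interval. By Lemma~\ref{lem:hook} it contains the endpoints of $\pi_n(D)$ for all $D\in\cD$.

Let $(D_1,D_2,A)\in\cE$. Then $\pi_n(A)$ is a limit of intervals $f^m(Y)$, where $Y$ is the convex hull of two intervals $Y_1,Y_2$ with $f^m(Y_i)\to\pi_n(D_i)$. Apply Lemma~\ref{lem:lap} to $f^m|_Y$. Each endpoint of $f^m(Y)$ is either an endpoint of a branch containing $f^m(Y)$, or the image of an endpoint of $Y$. In the second case it is an endpoint of some $f^m(Y_i)$. So the endpoints of $\pi_n(A)$ also lie in $\Theta$. All these endpoints depend continuously on the triple and determine it. Hence $\cD$ and $\cE$ are totally disconnected.

Fix $k$ and a small $\eps$, and take $\delta$ from Lemma~\ref{lem:manyhooks}. Every point $x$ of the line $\bigcup_m\iota_m(I)$ is the common endpoint of two adjacent arcs whose $\pi_k$-images have length $\eps$. These arcs contain hooks $D_1,D_2$ with $|\pi_k(D_i)|\ge\delta$. Then $x\in[D_1,D_2]$ and $|\pi_k([D_1,D_2])|\le2\eps$. Thus the set of $(D_1,D_2,A)\in\cE$ with $|\pi_k(D_i)|\ge\delta$ and $|\pi_k(A)|\le2\eps$ is compact, and its third coordinates cover a dense, hence the whole, subset of $X$. Cover this compact set by finitely many compact open sets $\cO$ of small diameter. For $k$ large and $\eps$ small, the sets $E(\cO)$ form a closed cover of $X$ of small mesh.

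Finally, $\cE$ has only countably many compact open subsets, and the whole construction is topological.
\end{proof}

\subsection{Slopes of type III}
We say that $f^m$ \emph{folds onto} an interval $Y$ \emph{at} its endpoint $y$ if there is an interval $Q$ around $c$ on which $f^m$ is a fold with turning value $f^m(c)=y$, and both laps have image $Y$.

\begin{lemma}\label{lem:copy}
Let $s$ be of type III and fix a grid on $I$. Let $g:J\to I$ be a folding map, not injective, whose image meets the skeleton $\Sigma$ and whose end and turning values lie in regions. Then $f^N\psi\sim g$ for some $N\ge1$ and some embedding $\psi:J\to I$.
\end{lemma}

\begin{proof}
We first show that, for a dense set of $y$, some iterate of $f$ folds onto $[y,1]$ at $y$, and that the same is true for $[0,y]$. Suppose that the left endpoints of branches of length at least $\delta$ are dense in an interval $U$ with $|U|<\delta$. (Right endpoints are treated in the same way.) The interval $U$ contains a lift $Y$ of $I$ under some $f^n$. Passing to the lift of $[c,1]$ and to $f^{n+1}$ if necessary, we can give $f^n|_Y$ either orientation. A branch of length at least $\delta$ with left endpoint in $Y$ contains the part of $Y$ to the right of that endpoint.

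So for a dense set of $y$ there is a lift of $[y,1]$ under some $f^m$, whose endpoint over $y$ is a turning point of $f^m$ or an endpoint of $I$. Passing to a forward image of this lift, or to its image under $\beta$ or $\beta^2$, we may assume that this endpoint is $c$. For all but finitely many $y$ the lift is so short that its mirror image in $c$ lies in $I$. The union of the two is the required interval $Q$. The other orientation gives $[0,y]$.

Now write $g=eh_1\cdots h_k$, where $e$ is an embedding and the $h_j:J_j\to J_{j-1}$ are surjective folds. Put $g_j=eh_1\cdots h_j$, and start with $\psi=e$ and $N=0$.

Suppose that $f^N\psi\sim g_{j-1}$. The turning value $y$ of $h_j$ is an endpoint of $J_{j-1}$, and by Lemma~\ref{lem:lap}, $g_{j-1}(y)$ is a turning value of $g$. So the component $R$ of $J_{j-1}\setminus g_{j-1}^{-1}(\Sigma)$ containing $y$ is mapped into a region. We may therefore change $\psi$ on $R$, shrinking its image, so that $\psi(y)$ is any prescribed point of $\psi(R)$. Choose this point so that some $f^m|_Q$ folds onto $\psi(J_{j-1})$ at $\psi(y)$. Then there is an embedding $\psi':J_j\to Q$ with $f^m\psi'=\psi h_j$, and so $f^{N+m}\psi'\sim g_j$.
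\end{proof}

\begin{proposition}\label{prop:III}
All cores of type III are homeomorphic, and in them every non-degenerate subcontinuum is a hook.
\end{proposition}

\begin{proof}
Let $g:I\to I$ be a surjective folding map. By Lemma~\ref{lem:lap} there is an embedding $\phi$ with $g\phi=\id$. Let $q$ be its detour. Take a finite grid without holes, of mesh less than $\eps$, whose skeleton avoids the end and turning values of $gq$. Lemmas~\ref{lem:copy} and~\ref{lem:reroute} give $N\ge1$ and a surjective folding map $r$ with $\|gr-f^N\|<\eps$. Starting with $u_0=\id$, apply this alternately to two slopes of type III, and use Lemma~\ref{lem:diagram}.

For the second statement, apply Lemma~\ref{lem:copy} with fine grids to a folding map which has three laps, each with image $\pi_n(D)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
The type is a topological invariant. Type I is characterized by the existence of non-folding points, and types II and III are separated by total disconnectedness of $\cD$. To a slope of type I or II assign the lattice $\cN_s$ together with a mark recording the type. To all slopes of type III assign one further structure. By Propositions~\ref{prop:I}--\ref{prop:III} this is a complete invariant.

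Regard each $X_s$ as a subset of $I^{\N}$. Finite unions, finite intersections and inclusion of compact sets are Borel, so it suffices to list generators of $\cN_s$ as Borel functions of $s$. This is clear for type I. For type II, the set $\cD$ is a Borel function of $s$ by Lemma~\ref{lem:hook}. The closure of the set of triples $(A_1,A_2,[A_1,A_2])$ has the countable dense subset obtained by taking $A_i=\iota_m(Y_i)$ with rational intervals $Y_i$. So $\cE$ is a Borel function of $s$, as a closed subset of a fixed locally compact space. Its compact open subsets are the sets $\cE\cap V$ which equal $\cE\cap\overline V$, where $V$ runs through the finite unions of relatively compact basic open sets.
\end{proof}

\section{The structure of guarded maps}\label{sec:guarded}

\subsection{Markings}
Fix a compact subset $C$ of the middle-thirds Cantor set, with at least two points. A compact set of reals is a \emph{$C$-set} if each of its non-isolated points has a neighbourhood in it which is the image of an open subset of $C$ under a monotone homeomorphism. This notion depends only on the order type of $C$. A $C$-set is a finite union, with disjoint convex hulls, of points and monotone copies of clopen convex subsets of $C$.

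A pair $(W,O)$, consisting of a set $W$ and an interval $O$, \emph{blocks} an interval $G$ if $G\subset O$ and $W\cap\Int G\ne\emptyset$. We call $O$ the \emph{range} of the pair.

\begin{definition}
A \emph{marking} $\bJ$ of an interval $J$ consists of the following data.
\begin{itemize}
\item A grid whose skeleton $\Sigma$ is a $C$-set. The holes have pairwise disjoint closures, and their endpoints are isolated in $\Sigma$.
\item Finitely many \emph{guards} $(W,O)$. Here $W$ is clopen in $\Sigma$, and each endpoint of $O$ is an isolated point of $\Sigma$ or an endpoint of $J$. Every non-isolated point of $\Sigma$ lies in $W\cap O$ for some guard. An interval is \emph{allowed} if its endpoints lie in no hole and no guard blocks it.
\item A set of allowed intervals called \emph{seals}, whose endpoints lie in $\Sigma$ and are endpoints of components of $J\setminus\Sigma$. This set contains the closures of all holes, and it differs in only finitely many elements from the set of closures of all components of $J\setminus\Sigma$.
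\end{itemize}
\end{definition}

Holes will be gaps in $\omega(c)$. Guards restrict where further holes may appear, and seals restrict where further guards may appear.

\begin{definition}
A \emph{morphism} $g:\bJ'\to\bJ$ is a folding map $g:J'\to J$ such that:
\begin{itemize}
\item[(M1)] points outside the holes are mapped outside the holes, and all turning values lie in regions;
\item[(M2)] if $x$ lies in no hole and $g(x)\in\Sigma$, then $\Sigma'$ and $g^{-1}(\Sigma)$ coincide near $x$;
\item[(M3)] images of allowed intervals are allowed;
\item[(M4)] every lift of a seal whose endpoints lie in no hole is a seal.
\end{itemize}
\end{definition}

Morphisms map regions into regions, and compositions of morphisms are morphisms. Whether an interval is allowed depends only on the $\sim$-classes of its endpoints. By Lemma~\ref{lem:lap}, equivalent folding maps have the same lifts of seals. So a folding map which is equivalent to a morphism, and has its turning values in regions, is a morphism.

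\subsection{Stations}
Fix $\sqrt2<\lambda_0<\lambda_1<2$. From now on ``expanding unimodal'' refers to these constants.

Choose $s_0\in(\lambda_0,\lambda_1)$ such that the critical orbit of $f_0:=f_{s_0}$ lands on $p$. Such a slope exists. Otherwise the preimages of $p$, which are dense, would move continuously with the slope without meeting the critical orbit, and the kneading sequence would be constant on $(\lambda_0,\lambda_1)$. The critical orbit of $f_0$ contains the preimage $\hat p\in(0,c)$ of $p$. Let $\alpha$ be the inverse of the increasing branch of $f_0$ near $p$.

Take an interval $B\subset(c,p)$ which misses this critical orbit. By Lemma~\ref{lem:lap}, for some $m$ there are disjoint lifts $B_0,B_1\subset\Int B$ of $B$ under $f_0^m$. The compact set $B^*=\bigcup_{j<m}f_0^j(B_0\cup B_1)$ also misses the critical orbit. Let $H\subset B^*$ be the union of the forward images of the Cantor set of points which stay in $B_0\cup B_1$ under $f_0^m$. Let $H^\circ$ consist of the points at which $H$ accumulates from both sides. Then $H\setminus H^\circ$ is countable, and both $H$ and $H^\circ$ are forward invariant.

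Using a lift of $I$ inside $B$, choose $w\in B$ whose orbit lands on $p$ and avoids $0,c,1$. Choose $\delta_0>0$ and a neighbourhood $V\subset(\delta_0,c)$ of $\hat p$ such that $[0,\delta_0]$ and $V\setminus\{\hat p\}$ miss $B^*$ and the orbit of $w$. Let $\Delta$ be the set of points whose orbit stays in $B^*$ until it hits $w$. It accumulates at every point of $H$.

Finally, fix an interval $\Omega\subset(0,p)$ with $c\in\Int\Omega$ and endpoints in $H^\circ$. The intervals $\alpha\beta^k(\Omega)$ converge to $\hat p$ and do not contain it.

Now let $f$ be expanding unimodal and equal to $f_0$ on $[\delta_0,1]$. Put $H_d=f^{-d}(H)$ and $H_d^\circ=f^{-d}(H^\circ)$. Consider a finite or infinite sequence of pairwise disjoint \emph{stations} $Z_i=\alpha\beta^{k_i}(\Omega)\subset V$, carrying markings $\bZ_i$ with skeleta $\Sigma_i$.

A \emph{copy} of $Z_i$ of \emph{order} $j\ge0$ is a component $S$ of $f^{-j}(Z_i)$. Its skeleton is $\Sigma(S)=S\cap f^{-j}(\Sigma_i)$. Its holes are the components in $S$ of the preimages of the holes of $\bZ_i$, and its seals are the lifts in $S$ of the seals of $\bZ_i$. Its guards are the pairs $(O'\cap f^{-j}(W),O')$, where $(W,O)$ is a guard of $\bZ_i$ and $O'\subset S$ is a component of $f^{-j}(O)$.

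\begin{definition}
These data form a \emph{guarded map} if the following hold.
\begin{itemize}
\item[(Z1)] The critical orbit meets neither $H$ nor the closure of a hole of any $\bZ_i$.
\item[(Z2)] Each $\Sigma_i$ lies in some $H_d^\circ$, and contains the endpoints of the ranges of $\bZ_i$.
\item[(Z3)] If a copy $S$ of positive order meets $\Sigma_i$, then:
\begin{itemize}
\item[(a)] $S$ is a copy of some $Z_{i'}$ with $i'<i$;
\item[(b)] $\Sigma(S)$ and $\Sigma_i$ coincide near each common point;
\item[(c)] no hole of $S$ meets $\Sigma_i$, and a hole of $S$ with an endpoint in $\Sigma_i$ lies in a hole of $\bZ_i$;
\item[(d)] no guard of $S$ blocks a seal of $\bZ_i$, and no guard of $\bZ_i$ blocks a seal of $S$ whose endpoints lie outside the holes of $\bZ_i$.
\end{itemize}
\end{itemize}
We write $K$ for the set of points which lie in no hole of any copy.
\end{definition}

The set $K$ is closed and forward invariant, and it contains the critical orbit. The sets $H_d$ are compact and forward invariant. They miss $\hat p$ and the critical orbit, so all iterates of $f$ are local homeomorphisms at their points. A copy of order at least $d$ misses $H_d$, and $H_d$ meets only finitely many stations. Hence \emph{only finitely many copies meet $H_d$}.

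\begin{lemma}\label{lem:copies}
Let $S,S'$ be copies. They are disjoint or nested, and if $S'\subsetneq S$, then $S'$ has the larger order. Their skeleta coincide near each common point. A hole of $S$ and a hole of $S'$ are nested or have disjoint closures. No guard of $S$ blocks a seal of $S'$ with endpoints in $K$.
\end{lemma}

\begin{proof}
After the first step, the orbit of $\partial Z_i$ stays in $[c,1]\cup H$ and so meets no station. Thus a copy contains no boundary point (relative to $I$) of a copy of smaller order. This gives the first claim.

For the other claims apply $f^j$, where $j$ is the smaller of the two orders. This map is a local homeomorphism at skeleton points, and it is injective on the seals of both copies, which by (Z1) include the closures of their holes. The claims then reduce to (Z3) or, for equal orders, to the definition of a marking.
\end{proof}

\subsection{Complete families}
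A finite set $\cV$ of copies containing $Z_1$ is \emph{complete} if every copy which meets the skeleton of a member is itself a member. Such a family defines a \emph{complete marking} $\bA$ of $I$ as follows.
\begin{itemize}
\item The holes of $\bA$ are the maximal holes of members.
\item The skeleton $\Sigma_{\bA}$ is the union of the skeleta of members, minus the holes.
\item The seals are those seals of members whose endpoints lie in $\Sigma_{\bA}$.
\item The guards are obtained from the guards $(W,O)$ of members by intersecting $W$ with $\Sigma_{\bA}$, and moving any endpoint of $O$ that lies in a hole inwards to the boundary of that hole. Degenerate guards are discarded.
\end{itemize}
By Lemma~\ref{lem:copies}, $\Sigma_{\bA}$ coincides near each of its points with the skeleton of a member, and $\bA$ is indeed a marking.

By completeness $\Sigma_{\bA}\subset K$. The critical orbit lies in the regions of $\bA$. No range meets both end regions, since $f$ is onto. Moreover, \emph{an interval with endpoints outside the holes is allowed in $\bA$ if and only if no guard of a member blocks it}. Indeed, if a guard blocked it through a point of a hole of $\bA$, that guard would block the closure of the hole, contrary to Lemma~\ref{lem:copies}.

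We assume from now on that $\bZ_1$ has a hole. A point of $\bigcup_dH_d^\circ$ is \emph{free} if it lies in a region of $\bA$ and in no copy outside $\cV$. A point is \emph{good} if its orbit lands on $p$ and avoids $0,c,1$ and the closures of the holes of all $\bZ_i$.

\begin{lemma}\label{lem:complete}
\begin{enumerate}
\item Every interval contains the closure of a hole of some copy.
\item Every finite set of copies lies in a complete family whose marking has arbitrarily small mesh.
\item Let $e\in\Sigma_{\bA}$ be an endpoint of a region $R$. Arbitrarily close to $e$, the region $R$ contains Cantor sets of free points lying in a single $H_d^\circ$. If there are only finitely many stations, then $R$ also contains good points arbitrarily close to $e$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Every interval contains a lift of $I$ under some iterate of $f$.

(2) Only finitely many copies contain a given one, so we first add all of those. Then, for each copy $S$ obtained so far, we add the finitely many copies $S'\subsetneq S$ which meet $\Sigma(S)$, and we repeat this step. By (Z3a), $S'$ belongs to an earlier station than $S$, so the process stops. A copy between $S'$ and $S$ also meets $\Sigma(S)$. Hence the family stays closed under passing to larger copies, and it is complete. By (1) we can begin with so many copies that all regions are short.

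(3) Let $e\in H_d^\circ$. The copies which contain $e$ are members, and the finitely many other copies which meet $H_d$ lie at a positive distance from $e$. So all points of $R\cap H_d^\circ$ near $e$ are free. They contain Cantor sets, because $H_d$ accumulates at $e$ from both sides. The orbit of a free point avoids $0,c,1$ and all closed holes. So if there are finitely many holes, the points of $f^{-d}(\Delta)$ sufficiently near it are good.
\end{proof}

\section{Construction of generic guarded maps}\label{sec:constr}

\subsection{Patterns}
A \emph{pattern} over a complete marking $\bA$ is a morphism $g:\bJ\to\bA$ whose image meets $\Sigma_{\bA}$.

\begin{definition}\label{def:realized}
The pattern is \emph{realized} if there are a station $Z_i$, an embedding $\psi:J\to\Int Z_i$ and $N\ge1$ with the following properties. We have $f^N\psi\sim g$. The marking $\bZ_i$ is the $\psi$-image of $\bJ$, with the two points $\psi(\partial J)$ added to the skeleton. Every copy $S$ of positive order which meets $\Sigma_i$ satisfies:
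\begin{itemize}
\item[(R1)] a point of $\psi(J)$ outside the holes of $\bZ_i$ lies in no hole of $S$, and if it lies in $\Sigma(S)$, then it is an interior point of $\psi(J)$ near which $\Sigma(S)=\Sigma_i$;
\item[(R2)] no guard of $S$ blocks the $\psi$-image of an allowed interval of $\bJ$;
\item[(R3)] every seal of $S$ which lies in $\psi(J)$ and has endpoints outside the holes of $\bZ_i$ is a seal of $\bZ_i$.
\end{itemize}
\end{definition}

Conditions (R1)--(R3) say that no other copy adds any structure to $\psi(\bJ)$. They imply (Z3b)--(Z3d) for $S$.

\begin{definition}
A guarded map is \emph{generic} if:
\begin{itemize}
\item[(G0)] $\Sigma_1$ consists of a set $W_1$ which is order isomorphic to $C$, and four points $o_-<a_1<W_1<b_1<o_+$. The only hole of $\bZ_1$ is $(b_1,o_+)$, and its only guard is $(W_1,[o_-,o_+])$. Its seals are the closures of the components of $[o_-,o_+]\setminus\Sigma_1$.
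\item[(G1)] The critical orbit visits every region of every complete marking infinitely often.
\item[(G2)] Every pattern over every complete marking is realized.
\end{itemize}
\end{definition}

\begin{proposition}\label{prop:exist}
For every $C$ there is a generic guarded map. It can be chosen so that its slope \eqref{eq:slope} is a Borel function of $C$.
\end{proposition}

We obtain it as a limit. Call a guarded map \emph{finite} if it has finitely many stations, $f$ is piecewise linear with slopes of modulus in $(\lambda_0,\lambda_1)$, and the critical orbit lands on $p$.

\subsection{Perturbations}
We use the following \emph{stability principle}. Let $f$ be finite, let $d$ be so large that $H_d$ contains all $\Sigma_i\cup\partial Z_i$, and let $\eta>0$. Suppose that $f'$ is expanding unimodal and equals $f$ on $[\delta,1]$. Orbits of $f$ and $f'$ agree until they enter $[0,\delta]$. So if $\delta$ is small, then for all $x$ and all $j\le d$, the points $f^j(x)$ and $f'^j(x)$ are equal, or both lie within $\eta$ of the same point of the critical orbit of $f$. That orbit is finite and misses $H_d$ and the closed holes.

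Hence, for small $\eta$, the sets $H_j$, $H_j^\circ$ for $j\le d$ are the same for $f$ and $f'$. So are all copies of order at most $d$, with their skeleta, holes, guards and seals. Also $f'^j\sim f^j$ for $j\le d$, with respect to any complete marking given in advance. Copies of higher order miss $H_d$, and so do all copies of any new station which is disjoint from $H_d$.

Now (Z3), completeness of a family, and (R1)--(R3) concern only the copies which meet a given subset of some $H_d$. Thus, for $d$ large and $\delta$ small, \emph{finitely many statements of this kind, or of the form $f^N\psi\sim g$, survive all changes of $f$ inside $[0,\delta]$ and all additions of stations disjoint from $H_d$}.

An interval $Y$ is \emph{clean for time $N$} if the intervals $f^j(Y)$, $0\le j<N$, meet no skeleton and no hole of any $\bZ_i$. Cleanness with respect to the existing stations is stable in the same sense.

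\begin{lemma}\label{lem:steer}
Let $f$ be finite, let $\delta>0$, and let $Y$ be an interval with a good endpoint $y$. Then there is a finite guarded map $f'$ with the same stations, equal to $f$ on $[\delta,1]$, such that some $f'^m|_Q$ folds onto $Y$ at $y$. Here $Q\subset\Int\Omega$ is clean for time $m$, and $m$ can be taken arbitrarily large.
\end{lemma}

\begin{proof}
Decrease $\delta$ so that the stability principle applies, $f$ is affine on $[0,\delta]$, and the orbits of $y$ and $f(0)$ avoid $[0,\delta]$. Let $f^l(f(0))=p$. Then $f^l$ maps a small neighbourhood $U$ of $f(0)$ homeomorphically onto a neighbourhood of $p$. We may assume that $U,\dots,f^l(U)$ avoid $[0,\delta]$ and all skeleta and holes of stations.

For large $k$ let $Y_k\subset U$ be the lift of $\beta^k(Y)$, and let $v$ be its endpoint over $\beta^k(y)$. Choose the parity of $k$ so that $v=\min Y_k$. Let $f'$ be affine on $[0,\delta]$ with $f'(0)=v$. As $k\to\infty$, we have $v\to f(0)$, and $Y_k=f'([0,\eta_k])$ with $\eta_k\to0$.

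Take $m=3+l+k$, and let $Q$ be the component of $f^{-2}([0,\eta_k])$ containing $c$. The images of $Q$ first stay close to the old critical orbit, and then lie in $[c,1]$, which contains no station. The new critical orbit then joins the orbit of $y$, so it satisfies (Z1) and lands on $p$.
\end{proof}

\begin{lemma}\label{lem:realize}
Let $f$ be finite, let $g:\bJ\to\bA$ be a pattern, and let $d$ and $\delta$ be given. By changing $f$ inside $[0,\delta]$ and adding one station disjoint from $H_d$, we can obtain a finite guarded map for which $\bA$ is still a complete marking and $g$ is realized.
\end{lemma}

\begin{proof}
All changes of $f$ are taken so small that they preserve what has been arranged before. Let $\cV$ be the family of $\bA$.

\textbf{Step 1: the folds.} We repeat the induction from the proof of Lemma~\ref{lem:copy}, adding the hypothesis that the image of $\psi$ is clean for time $N$. The component $R$ used there has an endpoint over $\Sigma_{\bA}$, and $f^N$ is a local homeomorphism at the $\psi$-image of this endpoint. By Lemma~\ref{lem:complete}(3) and cleanness, $\psi(R)$ contains a good point. Lemma~\ref{lem:steer} provides the required fold at this point and preserves cleanness. If $g$ is injective, we perform one such step using only one lap of $Q$.

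We end with an embedding $\psi_0:J\to\Int\Omega$ and an $N_0$ such that $f^{N_0}\psi_0\sim g$ and $\psi_0(J)$ is clean for time $N_0$.

\textbf{Step 2: the skeleton.} By (M2), the set $(\Sigma_{\bJ}\cup\partial J)\setminus g^{-1}(\Sigma_{\bA})$ is compact. It meets finitely many components $R$ of $J\setminus g^{-1}(\Sigma_{\bA})$, each of which is mapped into a region. By Lemma~\ref{lem:complete}(3), each $\psi_0(R)$ contains a Cantor set which $f^{N_0}$ maps to free points. Change $\psi_0$ on $R$, without enlarging its image, so that it sends the nowhere dense compact set $(\Sigma_{\bJ}\cup\partial J)\cap R$ into this Cantor set. Enlarge $d$ so that $H_d^\circ$ contains $\psi_0(\Sigma_{\bJ}\cup\partial J)$, $\Sigma_{\bA}$ and all old skeleta $\Sigma_{i'}$.

\textbf{Step 3: the station.} Take $k$ so large that $Z_i=\alpha\beta^k(\Omega)\subset V$ misses $H_d$, the critical orbit and the old stations. Put $\psi=\alpha\beta^k\psi_0$ and $N=N_0+k+1$, and define $\bZ_i$ as in Definition~\ref{def:realized}. Then (Z1) and (Z2) hold. No copy of $Z_i$ meets $H_d$, so (Z3) persists for the old stations and $\cV$ stays complete. At positive times the orbit of $\Sigma_i$ lies in $[c,1]\cup H_d$, which gives (Z3a).

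It remains to check (R1)--(R3) for a copy $S$ of positive order which meets $\Sigma_i$. If its order is less than $N$, then by cleanness $\psi(J)$ misses its skeleton and its holes, and there is nothing to prove.

Otherwise $f^N$ maps $S$ into a copy $S'$, and $S$ carries the structure pulled back from $S'$. The copy $S'$ contains a point of $f^N(\Sigma_i)$, that is, a free point or a point of $\Sigma_{\bA}$. So $S'\in\cV$. The map $f^N\psi$ is a morphism $\bJ\to\bA$, because it is equivalent to $g$ and its turning values lie on the critical orbit. Hence (M1) and (M2) give (R1), (M3) gives (R2), and (M1) and (M4) give (R3).
\end{proof}

\subsection{The limit}
\begin{proof}[Proof of Proposition~\ref{prop:exist}]
A \emph{task} is a complete family together with either a region of its marking or a pattern over it. We first show that countably many codes suffice to describe all tasks. A copy is named by the index of its station, its order and a rational interior point. A region is named by a rational point.

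Whether a pattern is realized does not change if we transport $\bJ$ by a homeomorphism or replace $g$ by an equivalent morphism. Composing $g$ with a homeomorphism supported in finitely many regions, we make its end and turning values rational. After reparametrization, $g$ is then piecewise linear with rational data. The set $\Sigma_{\bJ}\cap g^{-1}(\Sigma_{\bA})$ is cut out of $g^{-1}(\Sigma_{\bA})$ by finitely many rational intervals. The rest of $\Sigma_{\bJ}$ can be moved, inside the components of $J\setminus g^{-1}(\Sigma_{\bA})$, to a finite union of rational points and rational affine images of clopen convex subsets of $C$. Holes, guards and seals are then named by finitely many rational numbers.

List all codes so that each appears infinitely often. Start with $f_0$ and a station $Z_1=\alpha\beta^{k_1}(\Omega)$ which misses its critical orbit. Mark it as in (G0), with $\Sigma_1\subset\alpha\beta^{k_1}(H^\circ\cap\Int\Omega)$. No copy of positive order meets $\Sigma_1$, so this is a finite guarded map.

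At stage $n$, do nothing unless the $n$-th code describes a task for the current map. If it names a pattern, apply Lemma~\ref{lem:realize}. If it names a region, use Lemma~\ref{lem:steer} to make the critical orbit visit that region at a time later than $n$. Then choose $d_n\ge n$ and $\delta_n<1/n$ as in the stability principle. They are chosen to preserve everything achieved so far, and to keep the first $n$ points of the critical orbit away from $H$ and from the closed holes of the current stations. All later changes are made inside $[0,\delta_n]$, and all later stations miss $H_{d_n}$.

The maps converge uniformly to an expanding unimodal map $f$, which with all the stations forms a guarded map. A complete family of $f$ involves finitely many stations and bounded orders. By stability it is a complete family, with the same marking, at all sufficiently late stages. So each task of $f$ is carried out infinitely often, and $f$ is generic.

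All choices can be made from fixed countable lists. The maps at the finite stages have their data in $\Q(s_0)$. In Step 2, and for $\Sigma_1$, we can restrict monotone embeddings of the whole middle-thirds set, taken from a countable supply. The conditions on these choices are Borel in $C$, as they involve only countable quantifiers and the non-emptiness of $\sigma$-compact sets which are Borel functions of $C$. If we always take the first admissible choice, then $f$ and the slope \eqref{eq:slope} are Borel functions of $C$.
\end{proof}

\section{The core depends only on the order type of $C$}\label{sec:homeo}

In this section $f$ and $\tilde f$ are generic guarded maps for order isomorphic sets $C$ and $\tilde C$. They may have been built with different constants $\lambda_0,\lambda_1$. The $C$-sets and the $\tilde C$-sets are the same, so we can speak of morphisms between markings of the two maps.

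Let $\bA$ be a complete marking. Choose finitely many regions other than the end regions, and in each of them a hole of some copy whose closure lies in the region. Add these to the holes of $\bA$, their closures to the seals, and their endpoints to the skeleton. We call the result an \emph{enlargement} $\bA^+$. A morphism $g:\bB\to\bA$ \emph{splits} if there is an injective morphism $\phi:\bA^+\to\bB$ from some enlargement, such that $g\phi\sim\id$ with respect to $\bA$.

\begin{lemma}\label{lem:step}
Let $\bA$ and $\bB$ be complete markings of $f$ and $\tilde f$, and let $g:\bB\to\bA$ be a split morphism. Then there are $N\ge1$ and a folding map $r$ with $gr\sim f^N$, such that $r:\bA'\to\bB$ is a split morphism for the marking $\bA'$ of every sufficiently large complete family of $f$.
\end{lemma}

\begin{proof}
\textbf{Step 1: the map $r$.} Let $q:J\to I$ be the detour of $\phi$, and let $M$ be its third lap. Let $e_0<e_1$ be the extreme points of $\Sigma_{\bA}$. Choose an open interval $U_1\subset J$ which begins at a point of $\kappa_1((0,e_0))$ and ends in the second lap, so close to $M$ that the piece between $U_1$ and $M$ is mapped into an end region of $\bB$. Choose $U_2$ symmetrically on the other side of $M$.

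Define a marking $\bJ$ as follows. Pull $\bB$ back to $M$ by $q|_M$. Add $U_1,U_2$ as holes, their closures as seals, and their endpoints to the skeleton. Extend each range which reaches an end of $M$ to the adjacent endpoint of $U_1$ or $U_2$.

Then $q:\bJ\to\bB$ is a morphism. Indeed, $q$ maps each of the two end regions of $\bJ$ into a region. The image of an interval containing $U_1$ or $U_2$ meets both end regions of $\bB$, so it lies in no range. Between $U_1$ and $U_2$ the conditions hold by definition.

So $gq$ is a pattern over $\bA$. Let $Z_i$, $\psi$ and $N$ realize it. Apply Lemma~\ref{lem:reroute} with $F=f^N$ to obtain $r$ and $\tau$. Then $gr\sim f^N$.

\textbf{Step 2: $r$ is a morphism.} Consider the members of the family of $\bA$, together with the copies which provided the additional holes of $\bA^+$. Let $\bA'$ be the marking of any complete family $\cV'$ which contains $Z_i$ and all components of the $f^N$-preimages of these copies. All holes, skeleta, guards and seals of $\bA^+$ pull back to those of members of $\cV'$. Hence $f^N:\bA'\to\bA^+$ is a morphism. So is $\tau:\bA^+\to\bA^+$, and therefore so is $\phi\tau f^N:\bA'\to\bB$.

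The holes $\psi(U_1)$ and $\psi(U_2)$ of $\bA'$ divide the rest of $I$ into three intervals. Near the two outer ones, $r=\phi\tau f^N$. Near the middle one, $r=q\psi^{-1}$, and there $\bA'$ contains all the structure of $\psi(\bJ)$. Together with Lemma~\ref{lem:reroute}(4) this gives (M1) and (M2). It also gives (M3) and (M4) for intervals contained in one of the three parts.

Any other interval with endpoints outside the holes contains $\psi(U_1)$ or $\psi(U_2)$. Its image meets both end regions of $\bB$ and so is allowed. It contains a turning point of $r$ and so is not a lift of a seal.

\textbf{Step 3: $r$ splits.} Put $\ell=\psi\circ(q|_M)^{-1}$, so that $r\ell=\id$. Let $E$ be the union of those members of $\cV'$ which miss $\Sigma_i$. Then $\ell^{-1}(E)$ is compact and misses $\Sigma_{\bB}$. So it meets only finitely many regions $R$ of $\bB$, each in a compact set.

We define an embedding $\theta:I\to I$ which is the identity off these regions and maps each of them into itself. If $R$ is an end region, let $\theta(R)$ be so short that it misses $\ell^{-1}(E)$. Otherwise use Lemma~\ref{lem:complete}(1) to pick a hole $U_R$ of a copy for $\tilde f$ with $\overline{U_R}\subset R$, and let $\theta(U_R)\supset R\cap\ell^{-1}(E)$. The holes $U_R$ define an enlargement $\bB^+$. Put $\phi'=\ell\theta$. Then $r\phi'=\theta\sim\id$ with respect to $\bB$.

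If $x$ lies in no hole of $\bB^+$, then $\phi'(x)$ lies neither in $E$ nor in a hole of $\bZ_i$. So the only members of $\cV'$ which contain $\phi'(x)$ are $Z_i$ and copies satisfying (R1)--(R3). This gives (M1) and (M2) for $\phi':\bB^+\to\bA'$, by (R1). A range or a seal which contains an interval contains its endpoints. So (M3) and (M4) follow in the same way from (R2) and (R3).
\end{proof}

\begin{proposition}\label{prop:homeo}
The spaces $\varprojlim(I,f)$ and $\varprojlim(I,\tilde f)$ are homeomorphic.
\end{proposition}

\begin{proof}
By (Z3a), the first station alone is a complete family for each of the two maps. By (G0), a homeomorphism $u_0$ of $I$ carries the marking $\bA_1$ obtained for $\tilde f$ onto the marking $\bA_0$ obtained for $f$. This is a split morphism.

Apply Lemma~\ref{lem:step} alternately to $f$ and $\tilde f$. We obtain split morphisms $u_k:\bA_{k+1}\to\bA_k$, and iterates $v_k$ of $f$ (for $k$ even) or of $\tilde f$ (for $k$ odd), with $u_ku_{k+1}\sim v_k$ with respect to $\bA_k$. For $k\ge2$, the marking $\bA_k$ is chosen after $u_{k-1}$ and $v_{k-2}$. By Lemma~\ref{lem:complete}(2) we can make its mesh small in the sense of Lemma~\ref{lem:diagram}, and that lemma finishes the proof.
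\end{proof}

\section{The classification problem}\label{sec:class}

Let $f$ be a generic guarded map for $C$, and let $X=\varprojlim(I,f)$.

Every point of $K$ lies in the closure of the union of the regions of any complete marking. So (G1) and Lemma~\ref{lem:complete} show that $\omega(c)=K$, and that this is a Cantor set containing $c$. By Raines' theorem, the set of folding points is
$$K_X=\{x\in X:\pi_n(x)\in K\text{ for all }n\}.$$
As $[c,1]$ contains no station, $\iota_n(y)\in K_X$ if and only if $y\in K$.

\subsection{Virtual gaps}
Let $\cA\subset\Sub(X)$ be the set of arcs with both endpoints in $K_X$. By Lemma~\ref{lem:extreme}, all projections of such arcs have their endpoints in $K$. A \emph{gap} is an arc in $\cA$ whose interior misses $K_X$. A \emph{virtual gap} is an arc which is a limit of gaps in $\Sub(X)$. These notions are topological.

\begin{lemma}\label{lem:gaps}
\begin{enumerate}
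\item No projection of a gap is blocked by a guard of a copy. Hence, if $G$ is a virtual gap and $\pi_n(G)\subset\Int O$ for such a guard $(W,O)$, then $W$ misses $\Int\pi_n(G)$.
\item Let $G\in\cA$. If for all large $n$ no guard of a copy blocks $\pi_n(G)$, then $G$ is a virtual gap.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Suppose that $(W,O)$ blocks $\pi_n(G)$ for a gap $G$. Then $\pi_n(x)\in W$ for an interior point $x$ of $G$. Since $x\notin K_X$, some $\pi_m(x)$ with $m\ge n$ lies in a hole $U$ of a complete marking. The endpoints of $\pi_m(G)$ lie in $K$, so $\overline U\subset\pi_m(G)$. Thus a pullback of $(W,O)$ blocks the seal $\overline U$, whose endpoints lie in $K$. This contradicts Lemma~\ref{lem:copies}.

(2) Let $n$ be large, and let $\bA$ be a complete marking of very small mesh. The interval $\pi_n(G)$ is allowed. Move each of its endpoints slightly inwards into a region, unless a hole contained in $\pi_n(G)$ ends there. The resulting interval $Y$ is still allowed and meets $\Sigma_{\bA}$. Each of its endpoints lies in a region, or is isolated in $\Sigma_{\bA}$ and has a region on its outer side.

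Mark a slightly larger interval $J$ with the skeleton $\partial Y$, the hole $\Int Y$, the guard $(\partial Y,J)$ and the seal $Y$. The allowed intervals are $Y$ and the subintervals of the two margins, so the inclusion $J\to I$ is a pattern over $\bA$. Its realization gives a hole $U$ of a station such that $f^N(\overline U)$ is close to $\pi_n(G)$. Then $\iota_{n+N}(\overline U)$ is a gap close to $G$.
\end{proof}

\subsection{The core remembers the germs of $C$}
\begin{definition}
A \emph{comb} is a pair $(B,D)$, where $B\subset X$ is an arc and $D\subset B$ is a closed nowhere dense set containing its endpoints, such that:
\begin{itemize}
\item the closure of each component of $B\setminus D$ is a virtual gap;
\item no virtual gap contained in $B$ has a point of $D$ in its interior.
\end{itemize}
A compact ordered set is \emph{stable in $X$} if there is a non-empty open subset of $\cA$, every element of which contains a comb $(B,D)$ such that $D$, for one of the two orders of $B$, is isomorphic to the given set.
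\end{definition}

Stability is a topological property of $X$.

\begin{proposition}\label{prop:stable}
\begin{enumerate}
\item The set $C$ is stable in $X$.
\item Let $D$ be stable in $X$, and let $x\in D$ be a non-extreme point at which $D$ accumulates from one side. Then some one-sided neighbourhood of $x$ in $D$, on that side, is isomorphic or anti-isomorphic to a convex subset of $C$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) We use the notation of (G0). Let $Y$ be the convex hull of $W_1$. Every $A\in\cA$ close to $\iota_0([a_1,b_1])$ satisfies $Y\subset\pi_0(A)\subset(o_-,o_+)$. Let $B\subset A$ be a minimal subarc with $\pi_0(B)=Y$.

Only the endpoints of $B$ are mapped to $\partial Y$. Hence $f^n$ maps $\pi_n(B)$ onto $Y$, and interior to interior. By Lemma~\ref{lem:lap}, $\pi_n(B)$ is a lift of $Y$ for every $n$. So $\pi_0|_B$ is injective, and $D=B\cap\pi_0^{-1}(W_1)$ is isomorphic to $C$.

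We have $D\subset K_X$. Otherwise a point of $D$ would be interior to a gap contained in $A$, and by Lemma~\ref{lem:extreme} the $\pi_0$-image of this gap would be blocked. By Lemma~\ref{lem:gaps}(1), no virtual gap in $B$ has a point of $D$ in its interior.

Let $G$ be the closure of a component of $B\setminus D$. Each $\pi_n(G)$ is a lift of a seal of $\bZ_1$ and has its endpoints in $K$. By Lemma~\ref{lem:copies} it is not blocked, so $G$ is a virtual gap. Thus $(B,D)$ is a comb.

(2) If $A\in\cA$, then the arcs $\iota_n(\pi_n(A))$ belong to $\cA$ and converge to $A$. So some $\iota_n(I)$ contains a comb $(B,D)$ of the given order type. We identify $\iota_n(I)$ with $I$. The endpoints of virtual gaps in it lie in $K$, so $D\subset K$.

Let $\bA$ be a complete marking, and let $G$ be the closure of a region other than the end regions. A guard which blocked $G$ would belong to a copy meeting $\Sigma_{\bA}$, that is, to a member. This is impossible because $G$ is allowed. The intervals $\beta^l(G)$ are not blocked either, since a copy containing $\beta^l(G)$ has order at least $l$. So $G$ is a virtual gap, by Lemma~\ref{lem:gaps}(2).

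The point $x$ is interior to $B$. If the mesh of $\bA$ is small, all regions near $x$ have their closures in $B$, and hence they miss $D$. Therefore $D\subset\Sigma_{\bA}$ near $x$, and $x$ is not isolated in $\Sigma_{\bA}$. So there is a guard $(W,O)$ of $\bA$ with $x\in\Int O$ and $W=\Sigma_{\bA}$ near $x$.

By Lemma~\ref{lem:gaps}(1), short components of $B\setminus D$ near $x$ contain no point of $W$. Hence $D$ and $\Sigma_{\bA}$ coincide near $x$ on the side from which $D$ accumulates. As $\Sigma_{\bA}$ is a $C$-set, this proves (2).
\end{proof}

\subsection{Coding linear orders}
\begin{proof}[Proof of Theorem~\ref{thm:lower}]
For a linear order $L$ on $\N$, form the ordered sums
$$B_L=\Q+3+\Q+\sum_{l\in L}(\Q+2+\Q)+\Q+4+\Q,\qquad N_L=B_L+B_L+\cdots,$$
where $2,3,4$ denote finite orders, and put $M_L=N_L+1$. Identify the underlying set of $M_L$ with $\N$ in a fixed way, and let
$$C_L=\Big\{\sum_{n\in S}2\cdot3^{-n}: S\text{ is an initial segment of }M_L\Big\},$$
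with $\N=\{1,2,\dots\}$. This is a compact subset of the middle-thirds set, and it is a Borel function of $L$. It is ordered like the initial segments of $M_L$, and its bounded complementary intervals are ordered like $M_L$.

Choose $[\lambda_0,\lambda_1]\subset P$, and let $s(L)$ be the slope given by Proposition~\ref{prop:exist} for $C_L$. We have seen that $c$ is recurrent and $\omega(c)$ is a Cantor set. If $L\cong L'$, then $C_L$ and $C_{L'}$ are order isomorphic, so $X_{s(L)}$ and $X_{s(L')}$ are homeomorphic by Proposition~\ref{prop:homeo}. The same proposition shows that the homeomorphism type does not depend on $P$.

Conversely, suppose that $X_{s(L)}$ and $X_{s(L')}$ are homeomorphic. By Proposition~\ref{prop:stable}(1), $C_L$ is stable in $X_{s(L')}$. Apply Proposition~\ref{prop:stable}(2) to the point of $C_L$ given by the initial segment $N_L$, and pass to complementary intervals. We find that a final segment of $N_L$, and hence $B_L$, is isomorphic or anti-isomorphic to a convex subset of $M_{L'}$.

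This map preserves the maximal finite convex sets with more than one element, which are the blocks $2$, $3$ and $4$ displayed above. In $M_{L'}$, consider a $3$-block and a $4$-block with no other block of size $3$ or $4$ between them. They enclose $2$-blocks only if the $3$-block comes first, and then these $2$-blocks are ordered like $L'$. So the map is increasing, and $L\cong L'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Isomorphism of structures in any countable language is Borel reducible both to isomorphism of countable graphs and to isomorphism of countable linear orders \cite{FS,Gao}. So Theorem~\ref{thm:upper} reduces homeomorphism of cores to graph isomorphism, and Theorem~\ref{thm:lower} gives the reverse reduction.
\end{proof}

\end{document}
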